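\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\def\rr{{\mathbb R}}
\def\zz{{\mathbb Z}}
\def\dd{{\mathbb D}}
\def\mr{{\mathcal R}}
\def\mb{{\mathcal B}}
\def\id{{\rm id}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Bi-Lipschitz reflections over wild spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a bi-Lipschitz reflection over a wild $(n-1)$-sphere for every $n\geq4$, which answers the tameness question of Heinonen and Semmes negatively in these dimensions. The reflection induces Sobolev extension operators for both complementary domains.
\end{abstract}

\section{Introduction}

Let $\Sigma$ be a topological $(n-1)$-sphere in $\widehat{\rr^n}=\rr^n\cup\{\infty\}$. A \emph{reflection} over $\Sigma$ is a homeomorphism of $\widehat{\rr^n}$ which fixes $\Sigma$ pointwise and interchanges its two complementary domains. The sphere is \emph{tame} if a homeomorphism of $\widehat{\rr^n}$ carries it onto a polyhedron, and \emph{wild} otherwise. In the plane every Jordan curve is tame, and by Ahlfors \cite{Ahlfors} the curves which admit a quasiconformal reflection are the quasicircles. Bing \cite{Bing} discovered a reflection over a wild sphere in $\widehat{\rr^3}$. Heinonen and Semmes \cite[Question 26]{HS} asked whether a sphere which admits a quasiconformal reflection must be tame; see \cite{DPT} for a recent account. The question is usually quoted for $n=3$, but it arises in every dimension $n\geq3$.

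For $n=3$, Onninen and Pankka \cite{OP} constructed wild reflections of class $W^{1,p}$ for $p<2$. Freedman and Starbird \cite{FS} proved that no conjugate of Bing's reflection is H\"older continuous, Grillet \cite{Grillet} proved tameness for bi-Lipschitz involutions with constant close to one, and Hamilton \cite{Hamilton} has announced tameness in the quasiconformal case. For $n\geq4$, the closest result known to us is also in \cite{FS}: infinite connected sums of doubled contractible manifolds give Lipschitz involutions which are not conjugate to smooth ones. Their fixed sets have infinitely generated fundamental groups and are not manifolds. These examples therefore leave open whether a fixed \emph{sphere} can be wild.

Reflections over singular boundaries also appear in the work of Koskela and Zhu \cite{KZ} on cuspidal domains. They build a reflection directly on model regions adapted to the singularity, estimate its differential on each region, and use composition with it as an extension operator. No flattening of the boundary is needed in this scheme. In Theorem \ref{thm:ext} we use such an operator for a boundary which cannot be flattened even topologically.

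\begin{thm}\label{thm:main}
For every $n\geq4$ there is a topological $(n-1)$-sphere $\Sigma\subset\widehat{\rr^n}$ with $\infty\in\Sigma$ such that\\
$(1):$ there is a reflection $\mr$ over $\Sigma$ with $\mr\circ\mr=\id$, which is bi-Lipschitz in both the Euclidean and the spherical metric;\\
$(2):$ the fundamental groups of the two complementary domains of $\Sigma$ are not finitely generated. In particular, $\Sigma$ is wild.
\end{thm}

Bi-Lipschitz maps are quasiconformal, so the answer to the question is negative for all $n\geq4$. For $n=4$, our sphere and reflection are smooth outside a Cantor set. The construction does not apply to $n=3$, and we make no claim about that case.

For the complement of an outward cusp, no reflection induces a $W^{1,p}$-extension operator when $p>n-1$, see \cite[Theorems 1.2 and 1.3]{KZ}. Wildness causes no such restriction.

\begin{thm}\label{thm:ext}
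Let $\Sigma$ and $\mr$ be the sphere and the reflection constructed for Theorem \ref{thm:main}, and let $\Omega$ be either complementary domain. Set $Eu=u$ on $\Omega$ and $Eu=u\circ\mr$ on $\rr^n\setminus\overline\Omega$. Then $E$ is a bounded linear extension operator from $W^{1,p}(\Omega)$ to $W^{1,p}(\rr^n)$ for every $1\leq p\leq\infty$.
\end{thm}

Let us describe the construction in $\rr^4$. The model regions are tubular neighborhoods of closed surfaces with an involution. We cut such a surface into symmetric regions, and replace it by the doubles of the regions, clasped along the cuts. The clasp is that of Alexander's horned sphere \cite{Alexander}. Special cases of the operation are Blankinship's version of Antoine's necklace \cite{Blankinship} and the spun Bing double, see \cite{Daverman}. For self-similar defining sequences in quasiconformal geometry, see \cite{Semmes,PW}. As in \cite{Bing}, we move the new surfaces by isotopies which do not respect the symmetry, and in particular we rotate them along themselves.

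The new point concerns the double of an annulus. After a quarter turn, the involution which it inherits becomes the exchange of its two sheets, and this remains true however the annulus is deformed. We deform it into a thin comb. Every point of the double is then close to the fixed set, and the double can be cut into small symmetric pieces of finitely many shapes. In $\rr^3$ the annulus would be an interval, which admits no such deformation.

\section{Preliminaries}

We write $\dd$ for the closed unit disk in $\rr^2$ and $y=(y_1,y_2)$ for its points. Smooth means $C^\infty$, and similarities may reverse orientation. We fix a smooth odd function $\chi:\rr\to[-2,2]$ with $\chi=2$ on $[1,\infty)$ and $\chi'>0$ on $(-1,1)$.

\begin{defn}
A symmetric surface is a pair $(S,\tau)$, where $S$ is the smooth double of a compact connected orientable surface with nonempty boundary, and $\tau$ interchanges the two halves. The fixed set of $\tau$ is denoted by $S^\tau$.

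A block is a smooth embedding $e$ of $S\times\dd$ into a $4$-manifold, where $(S,\tau)$ is a symmetric surface. Its image $|e|$ carries the involution
\[\sigma_e:=e\circ(\tau\times\id)\circ e^{-1}.\]
A system is a finite family of blocks with disjoint images.
\end{defn}

The \emph{core} of $e$ is its restriction to $S\times\{0\}$, and its \emph{meridians} are the loops $e(\{x\}\times\partial\dd)$. The components of $e(S^\tau\times\{0\})$ are its \emph{fixed circles}, and those of $e(S^\tau\times\dd)$ are its \emph{fixed solid tori}. We identify $e$ with $e\circ(q\times\id)$ when $q$ is a diffeomorphism between symmetric surfaces which conjugates their involutions.

An \emph{isotopy} is a smooth one-parameter family of systems with the same underlying symmetric surfaces. It need not respect any ambient symmetry. Thus $e$ is isotopic to $e\circ(\psi\times\id)$ whenever $\psi:S\to S$ is isotopic to the identity, even if $\psi$ does not commute with $\tau$.

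We use two standard facts, see \cite[Chapters 4 and 8]{Hirsch}. First, an isotopy of a system in an open set extends to an ambient isotopy with compact support in that set. Second, the isotopy class of a system is determined by its cores and the homotopy classes of their normal framings. In particular, a block $e$ in $\rr^4$ with core $c$ is isotopic within $|e|$ to a block
\begin{equation}\label{eq:normal}
(x,y)\mapsto c(x)+\lambda(x)\big(y_1\nu_1(x)+y_2\nu_2(x)\big),
\end{equation}
where $\nu_1,\nu_2$ is an orthonormal normal frame and $\lambda$ is any sufficiently small positive smooth function.

We now define the basic operation. Let $S$ be a closed connected orientable surface, and let $f:S\to[-2,2]$ be a smooth surjection without critical values in $[-1,1]$. On $S\times\dd$ set
\[F_+:=(16y_1^2-1-f,\ y_2),\qquad F_-:=(16y_2^2-1+f,\ y_1),\]
and $S_\pm(f):=F_\pm^{-1}(0)$. These are disjoint smooth closed surfaces in the interior of $S\times\dd$, and $dF_\pm$ gives them normal framings. The surface $S_\pm(f)$ is the double of
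\[Y_\pm(f):=\{\pm f\geq-1\}\subset S.\]
Its two sheets are interchanged by $\rho(x,y):=(x,-y)$.

Suppose that $(S,\tau)$ is symmetric. We call $f$ \emph{admissible} if, in addition, $f\circ\tau=f$ and every component of $Y_+(f)$ and of $Y_-(f)$ meets $S^\tau$. Then every component $S_i$ of $S_+(f)\cup S_-(f)$ is invariant under $\tau\times\id$. Its fixed set consists of circles, because $\pm1$ are regular values of $f|_{S^\tau}$ as well. These circles separate the parts lying over the two halves of $S$. Hence the restriction $\tau_i$ of $\tau\times\id$ makes $S_i$ a symmetric surface. The above framings and the normal exponential map of an invariant metric give a system of thin blocks $j_i:S_i\times\dd\to S\times\dd$ with
\begin{equation}\label{eq:equiv}
j_i\circ(\tau_i\times\id)=(\tau\times\id)\circ j_i.
\end{equation}

\begin{defn}
The system $\{j_i\}$, possibly followed by a contraction $(x,y)\mapsto(x,ry)$ with $0<r<1$, is called a splitting of $S\times\dd$ by $f$. A pattern in $S\times\dd$ is a system obtained from a splitting by finitely many times replacing a block by its compositions with the blocks of a splitting of its domain.
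\end{defn}

All blocks of a pattern satisfy (\ref{eq:equiv}).

Wildness will be detected by the group $\Gamma$ with generators $g_w$, indexed by the finite words $w$ in the letters $0,1$, and relations $g_w=[g_{w0},g_{w1}]$. It is the increasing union of the free groups on $\{g_w:w\text{ has length }k\}$. Hence $g_w\neq1$ for all $w$, and every finitely generated subgroup of $\Gamma$ is free.

The \emph{exterior} of a system in $\rr^4$ is the complement in $\widehat{\rr^4}$ of the interiors of its blocks. We call a homomorphism from the fundamental group of the exterior to $\Gamma$ \emph{adapted} if, on the boundary $S\times\partial\dd$ of each block, it factors through the projection to $\pi_1(\partial\dd)$ and sends a meridian to a conjugate of some $g_w^{\pm1}$.

\begin{lem}\label{lem:group}
Replace a block $e$ of a system in $\rr^4$ by a system which is isotopic, in the interior of $|e|$, to the image under $e$ of a pattern. Then every adapted homomorphism for the old system extends to an adapted homomorphism for the new one.
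\end{lem}

\begin{proof}
By isotopy extension and induction, it suffices to treat one splitting with very thin blocks. Let $f$ be its function. In $[-2,2]\times\dd$ consider the clasped arcs
\[\gamma_+:=\{t=16y_1^2-1,\ y_2=0\},\qquad \gamma_-:=\{t=1-16y_2^2,\ y_1=0\}.\]
The fundamental group of their complement $W$ is free on suitable meridians $a,b$ of the two arcs, and $\{0\}\times\partial\dd$ represents $[a,b]$; see \cite[Example 2B.2]{Hatcher}.

Let $g\in\Gamma$ be the image of the meridian of $e$. It is conjugate to $[g_{w0},g_{w1}]$ or to $[g_{w1},g_{w0}]$. So there is a homomorphism $\pi_1(W)\to\Gamma$ which sends $[a,b]$ to $g$, and each of $a,b$ to a conjugate of a generator. The map $(x,y)\mapsto(f(x),y)$ takes the complement of $S_+(f)\cup S_-(f)$ into $W$. The resulting homomorphism to $\Gamma$ agrees with the given one on the connected set $S\times\partial\dd$, and van Kampen's theorem gives the extension.

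The boundary of a new block is mapped into a punctured tubular neighborhood of $\gamma_\pm$. The fundamental group of this neighborhood is infinite cyclic, and the class of the image of a loop is the winding number of $F_\pm$ along the loop. By the choice of the framing, this is the winding number of its projection to $\partial\dd$. Thus the extension is adapted.
\end{proof}

The next lemma turns approximate similarities into exact ones.

\begin{lem}\label{lem:straight}
Let $b$ be a block whose closed $\delta$-neighborhood $N$ lies in a ball $B\subset\rr^4$. Let $\Phi:B\to\rr^4$ be smooth, and let $A$ be a similarity with
\[\|A^{-1}\circ\Phi-\id\|_{C^1(B)}<\min\{1/2,\delta/3\}.\]
Then $\Phi\circ b$ is isotopic to $A\circ b$ in the interior of $\Phi(N)$.
\end{lem}

\begin{proof}
Put $G=A^{-1}\circ\Phi$. Since $B$ is convex, the maps $(1-t)G+t\,\id$, $0\leq t\leq1$, are embeddings. They take $|b|$ into its $\delta/3$-neighborhood. By the Brouwer fixed point theorem, $G(N)$ contains the $2\delta/3$-neighborhood of $|b|$.
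\end{proof}

\section{Main Results}

Both theorems rest on the following proposition. Property $(1)$ will give the Lipschitz bound. Properties $(2)$ and $(3)$ will show that the fixed set is a sphere.

\begin{prop}\label{prop:pattern}
There is a finite set $\mb$ of blocks in $\rr^4$ with the following property. Let $e:S\times\dd\to\rr^4$ be any block, let $\epsilon>0$, and fix a Riemannian metric on $S^\tau\times\dd$. Then there is a pattern $\{j_i\}$ in $S\times\dd$ such that\\
$(1):$ the system $\{e\circ j_i\}$ is isotopic in the interior of $|e|$ to a system $\{A_i\circ e_i\}$ of blocks of diameter less than $\epsilon$, where $e_i\in\mb$ and the $A_i$ are similarities;\\
$(2):$ for each $i$, the fixed solid tori of $j_i$ all lie in one component of $S^\tau\times\dd$;\\
$(3):$ the link formed by all fixed circles of the pattern is isotopic, in the interior of $S^\tau\times\dd$, to a link whose components have length less than $\epsilon$.
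\end{prop}

We first prove it when $S$ is a torus, and then reduce the other cases to this one.

\subsection{Patterns for a torus}\label{sec:torus}

We begin with a flat model. Let $H\geq5$ be an integer and let $\alpha=\rr\times\{0\}$. Let $\beta\subset\rr^2$ be the curve made of the segments
\[[m,m+\tfrac12]\times\{1\},\qquad [m+\tfrac12,m+1]\times\{H-1\},\qquad \{\tfrac m2\}\times[1,H-1],\qquad m\in\zz,\]
with its corners rounded in a fixed way within distance $1/10$. The translates of $\alpha$ and $\beta$ by $\{0\}\times H\zz$ divide the plane into combs with teeth of width $1/2$. Let $d$ be the signed distance to these curves, positive on the combs lying immediately above the translates of $\alpha$. For a small absolute constant $\delta_0>0$, the function
\[f_H:=\chi(d/\delta_0)\]
is smooth and invariant under $\zz\times H\zz$. The components of $Y_\pm(f_H)$ are slightly enlarged combs.

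The \emph{cross-cuts} of $Y_\pm(f_H)$ are the following segments. For both signs, take the components of its intersection with the lines $x_2=m$, where $m\equiv2,\dots,H-2\pmod H$. Add the components of the intersection of $Y_+(f_H)$ with the lines $x_1\in\frac14+\zz$, and of $Y_-(f_H)$ with the lines $x_1\in\frac34+\zz$. Each cross-cut crosses a straight part of its comb at a right angle. Together they divide the combs into disks of diameter less than $5$. Let $d_\pm$ be the distance to the cross-cuts of $Y_\pm(f_H)$, and define on $S_\pm(f_H)$
\[f'_\pm(x,y):=\chi\big(d_\pm(x)/\delta_0-2\big).\]

Let $k\geq1$ and $Q$ be integers, and let $T$ be the quotient of $\rr^2$ by the lattice generated by $(k,0)$ and $(Q,H)$. All the above data descend to $T$. There $\alpha$ and $\beta$ are disjoint simple closed curves in the class $(k,0)$, and $Y_\pm(f_H)$ are annuli. We regard the tori $S_\pm(f_H)\subset T\times\dd$ as symmetric surfaces \emph{with the involution $\rho$}. Using their framings and the Euclidean normal exponential map, we thicken them to disjoint blocks $b_\pm$.

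The functions $f'_\pm$ are admissible for $\rho$. Indeed, they do not depend on $y$. Where $|f'_\pm|\leq1$, their derivative along the straight part of the comb is nonzero. Finally, every piece of a comb reaches the boundary of the comb, over which the fixed set of $\rho$ lies. Splitting $b_\pm$ by $f'_\pm$, we obtain a system $\mathcal C$ in $T\times\dd$.

Each block of $\mathcal C$ lifts to a block of bounded diameter in $\rr^2\times\dd\subset\rr^4$. The construction is local and commutes with translations, and increasing $H$ only repeats a fixed section of each tooth. We may therefore use fixed radii for all tubular neighborhoods. Then, as $k,Q,H$ vary, the lifted blocks fall into finitely many classes up to translation. Moreover, for an absolute constant $\delta>0$, distinct lifted blocks have disjoint closed $\delta$-neighborhoods in $\rr^2\times\dd$. We put one block from each class into $\mb$.

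\begin{proof}[Proof of Proposition \ref{prop:pattern} for a torus]
A symmetric torus is the double of an annulus. So we may take $S=(\rr/\zz)^2$ and $\tau(s,\theta)=(s,-\theta)$. The function
\[f_0(s,\theta):=\chi\big(10(\tfrac14-|\theta|)\big),\qquad|\theta|\leq\tfrac12,\]
is admissible. Let $\{j_+,j_-\}$ be a splitting by $f_0$. The fixed solid tori of $j_+$ lie over $\theta=0$, and those of $j_-$ over $\theta=\frac12$. Hence $(2)$ holds for every further splitting of $j_\pm$.

We have $S_\pm(f_0)=\rr/\zz\times C_\pm$, where $C_\pm$ is a closed plane curve with two perpendicular axes of symmetry. In a suitable parameter $t\in\rr/\zz$ on $C_\pm$, proportional to arc length, $\tau\times\id$ acts by $t\mapsto-t$ and $\rho$ acts by $t\mapsto\frac12-t$. Therefore the quarter turn
\begin{equation}\label{eq:turn}
(s,t)\mapsto(s,t-\tfrac14)
\end{equation}
conjugates $\rho$ to $\tau\times\id$ on $S_\pm(f_0)$. It is isotopic to the identity.

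Give $S$ the metric induced by the core $c$ of $e$. By uniformization there is a conformal diffeomorphism $\phi:\mathbb C/(\zz+\omega\zz)\to S$, where ${\rm Im}\,\omega>0$ and the period $1$ corresponds to the circles of $S^\tau$. For large $k$ put $Q=\lfloor k\,{\rm Re}\,\omega\rfloor$ and $H=\lfloor k\,{\rm Im}\,\omega\rfloor$, and let $T$ and $\mathcal C$ be as above. The real linear map $L_k$ with $L_k(k,0)=1$ and $L_k(Q,H)=\omega$ satisfies $kL_k\to\id$. It induces a diffeomorphism $\phi_k=\phi\circ L_k:T\to S$.

Let $\lambda_0$ be the conformal factor of $\phi$, regarded as a function on $S$. Let $\tilde e$ be the block (\ref{eq:normal}) with $\lambda=\lambda_0/k$, and set
\[\Phi_k:=\tilde e\circ(\phi_k\times\id):T\times\dd\to|e|.\]
The same formula defines $\Phi_k$ on $\rr^2\times\rr^2$. On each ball of a fixed radius centered on $\rr^2\times\{0\}$, the matrix $kD\Phi_k$ differs by $o(1)$ from a constant conformal matrix whose norm is a value of $\lambda_0$. The error is uniform in the center. Thus, for large $k$, Lemma \ref{lem:straight} applies to all blocks of $\mathcal C$, in disjoint neighborhoods. It follows that $\Phi_k\circ\mathcal C$ is isotopic in the interior of $|e|$ to a system of similar copies of blocks in $\mb$, with diameters $O(1/k)$.

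To prove $(1)$, we show that $\Phi_k\circ\mathcal C$ is isotopic to the image of a pattern. The curves $\phi_k(\alpha)$ and $\phi_k(\beta)$ are disjoint and isotopic to the circles $\theta=\pm\frac14$. Hence some diffeomorphism $\psi$ of $S$, isotopic to the identity, carries these circles to those curves. We may choose it to match the signs of the two complementary annuli and the collar coordinates used in $f_0$ and $f_H$. Then $h:=\psi^{-1}\circ\phi_k$ satisfies $f_H=f_0\circ h$. The map $h\times\id$ takes $S_\pm(f_H)$ onto $S_\pm(f_0)$, preserves the framings, and commutes with $\rho$. Following it by (\ref{eq:turn}), we obtain isomorphisms of symmetric surfaces
\[q_\pm:(S_\pm(f_H),\rho)\to(S_\pm(f_0),\tau\times\id).\]
Since $\psi$ and (\ref{eq:turn}) are isotopic to the identity, the systems
\[\{\Phi_k\circ b_\pm\}\qquad\text{and}\qquad\{e\circ j_\pm\circ(q_\pm\times\id)\}\]
are isotopic in the interior of $|e|$. Define the pattern by splitting $j_\pm$ by the admissible functions $f'_\pm\circ q_\pm^{-1}$, with the tubular neighborhoods transported by $q_\pm\times\id$. Its image under $e$ is isotopic to $\Phi_k\circ\mathcal C$, and $(1)$ follows.

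For $(3)$, let $\gamma$ be one of the four fixed circles of $j_\pm$. Its length $\ell$ does not depend on $k$. Under $q_\pm$ it corresponds to a boundary curve of a comb, which meets $m\geq k$ cross-cuts. The sets $\{f'_\pm\geq-1\}$ and $\{f'_\pm\leq1\}$ thus cover $\gamma$ by a cyclic chain of $2m$ arcs, in which only consecutive arcs overlap. The new fixed circles in the solid torus $\gamma\times\dd$ are the doubles of these arcs. An isotopy of $\gamma$ makes the $4m$ endpoints equally spaced, so that each arc has length $3\ell/(4m)$. After we contract the factor $\dd$ sufficiently, each double has length at most $2\ell/k$. This gives $(3)$ for large $k$.
\end{proof}

\subsection{Patterns for the other surfaces}

We now concentrate the Euler characteristic in small blocks of two fixed shapes, so that only tori remain.

\begin{proof}[Proof of Proposition \ref{prop:pattern} in the remaining cases]
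We will choose finitely many points $v\in S^\tau$. Around them we take disjoint charts $\kappa_v$, with $\kappa_v(0)=v$, in which $\tau(x_1,x_2)=(-x_1,x_2)$. We also take a $\tau$-invariant metric $g$ on $S$ which is Euclidean in these charts. For small $r>0$ we work with the metric $r^{-2}g$, and near $v$ with the coordinate $x$ given by $\kappa_v(rx)$.

Suppose first that $S$ is a sphere. Choose two points $v$. Let $f=\chi(5-|x|)$ near each of them, and $f=-2$ elsewhere. This function is admissible. The splitting by $f$ consists of one torus block and two sphere blocks. In the coordinates $(x,y)$, the sphere blocks may be taken equal to one fixed block $b_0$ in $\rr^4$.

Suppose next that $S$ has genus at least two. Then $S/\tau$ has negative Euler characteristic, so disjoint arcs cut it into hexagons, each with three alternate sides on $S^\tau$. In each hexagon choose $v$ inside one of these three sides. Join it to the other two by arcs which meet only at $v$. The double of the two arcs is an invariant figure eight $G_v$, each of whose loops crosses $S^\tau$ at one point besides $v$. The double of the hexagon is a pair of pants and a regular neighborhood of $G_v$. Consequently $S\setminus\bigcup_vG_v$ consists of invariant annuli, all of which meet $S^\tau$. We choose the arcs so that $G_v$ is smooth away from $v$ and equals the cross $\{|x_1|=|x_2|\}$ near $v$.

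Take the neighborhoods of the $G_v$ of radius $1$ in the metric $r^{-2}g$, and round the four corners at each $v$ in a fixed symmetric way. Let $d$ be the signed distance to their boundary, positive inside, and let $f=\chi(d/\delta_1)$ with a small absolute constant $\delta_1$. For small $r$ this function is admissible. The components of $S_-(f)$ are tori, and $S_+(f)$ has one component $S_v$ over each $G_v$.

Split the block of $S_v$ once more, by the function $f'$ which equals $\chi(5-|x|)$ over $\{|x|\leq10\}$ and $-2$ elsewhere. Over $\{4\leq|x|\leq6\}$ the surface $S_v$ consists of four straight tubes, so $f'$ has no critical values in $[-1,1]$. The set $Y_+(f')$ is a sphere with four holes. The set $Y_-(f')$ consists of two annuli, one along each loop of $G_v$. All three meet the fixed set, so $f'$ is admissible. We obtain two torus blocks and one block of genus three, which lies over $\{|x|<7\}$.

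As $r\to0$, the data in the metric $r^{-2}g$ converge locally to those of a straight cross or a straight line in the plane. We can therefore use fixed radii for the tubular neighborhoods. The genus three block is then one fixed block $b_3$ in the coordinates $(x,y)$. We add $b_0$ and $b_3$ to $\mb$, which completes its definition.

In both cases, follow the first splitting by the contraction $y\mapsto ry$. We have obtained a pattern consisting of torus blocks and of \emph{small} blocks. The latter are the images of $b_0$ or $b_3$ under
\[K_{v,r}(x,y):=(\kappa_v(rx),ry).\]
In these coordinates each small block has a neighborhood of fixed size which misses the other blocks. Each small block satisfies $(2)$, and its fixed circles have length $O(r)$.

Isotope $e$ to the form (\ref{eq:normal}) with a constant $\lambda$. Then precompose it with $\psi\times\id$, where $\psi$ is isotopic to the identity and each $D(c\circ\psi\circ\kappa_v)(0)$ is $\lambda$ times an isometry. The resulting block $\tilde e$ does not depend on $r$. On bounded sets, $r^{-1}D(\tilde e\circ K_{v,r})$ converges uniformly to a constant conformal matrix. For small $r$, Lemma \ref{lem:straight} therefore moves the images under $\tilde e$ of the small blocks to similar copies of $b_0$ or $b_3$ of diameter $O(r)$, without meeting the other blocks.

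Fix $r$ so small that these diameters and the above lengths are less than $\epsilon$. For each torus block $j$ of the pattern, apply the result of Section \ref{sec:torus} to $\tilde e\circ j$, with the metric pulled back by $j$. Replace $j$ by its compositions with the blocks of the resulting pattern. The isotopies required in $(1)$ and $(3)$ take place inside the disjoint torus blocks and their fixed solid tori, respectively. Hence the final pattern satisfies $(1)$--$(3)$.
\end{proof}

\subsection{The reflection $\mr$}

Let $\mr_0$ be the reflection of $\rr^4$ in the hyperplane $\{x_1=0\}$. Let $S^2\subset\rr^3$ be the unit sphere with the corresponding involution, and define
\[e_0:S^2\times\dd\to\rr^3\times\rr,\qquad e_0(x,y):=((2+y_1)x,\ y_2).\]
Then $\mr_0=\sigma_{e_0}$ on $|e_0|$.

Apply Proposition \ref{prop:pattern} once to each $e\in\mb\cup\{e_0\}$. We take $\epsilon=\min\{\frac14,\frac12{\rm diam}\,|e|\}$, and a product metric in which every circle of $S^\tau$ has length one. By isotopy extension, there is a diffeomorphism $\Psi_e$ with compact support in the interior of $|e|$ such that
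\begin{equation}\label{eq:Psi}
\Psi_e\circ e\circ j_i=A_i\circ e_i\quad\text{for all }i.
\end{equation}

The only block of generation $0$ is $e_0$. If $A\circ e$ is a block of generation $k$, with $A$ a similarity and $e\in\mb\cup\{e_0\}$, its children $A\circ A_i\circ e_i$ are blocks of generation $k+1$. Let $X_k$ be the union of the images of the blocks of generation $k$. Their diameters are at most $C2^{-k}$, and $X:=\bigcap_kX_k$ is a Cantor set.

Let $\Psi_k$ be the diffeomorphism which equals $A\circ\Psi_e\circ A^{-1}$ on each block $A\circ e$ of generation $k$, and the identity elsewhere. Define smooth involutions
\[\mr_{k+1}:=\Psi_k\circ\mr_k\circ\Psi_k^{-1}.\]
By (\ref{eq:equiv}), (\ref{eq:Psi}) and induction, $\mr_k=\sigma_b$ on every block $b$ of generation $k$. Thus $\mr_{k+1}=\mr_k$ outside $X_k$, while on each component of $X_k$ the map $\mr_{k+1}$ is conjugate by a similarity to one of the finitely many maps $\Psi_e\circ\sigma_e\circ\Psi_e^{-1}$. Conjugation by a similarity preserves the operator norm of the differential. Hence
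\begin{equation}\label{eq:lip}
|D\mr_k|\leq L:=\max_{e\in\mb\cup\{e_0\}}\ \max_{|e|}\big|D(\Psi_e\circ\sigma_e\circ\Psi_e^{-1})\big|<\infty
\end{equation}
on $\rr^4$ for all $k$.

For $m\geq k$, the map $\mr_m$ agrees with $\mr_k$ outside $X_k$ and preserves each component of $X_k$. So $\mr_k$ converges uniformly to an involution $\mr$. By (\ref{eq:lip}), $\mr=\mr^{-1}$ is $L$-Lipschitz. It fixes every point of $X$, and near any other point it agrees with some $\mr_k$. We set $\mr(\infty)=\infty$, and denote by $\Sigma$ the fixed set of $\mr$ in $\widehat{\rr^4}$.

\subsection{Proof of Theorem \ref{thm:main}}

\begin{lem}\label{lem:sphere}
The set $\Sigma$ is homeomorphic to $S^3$.
\end{lem}

\begin{proof}
The fixed set $\Sigma_k$ of $\mr_k$ in $\widehat{\rr^4}$ is a smooth $3$-sphere, since $\Sigma_{k+1}=\Psi_k(\Sigma_k)$. It meets $X_k$ in the fixed solid tori of the blocks of generation $k$. We construct diffeomorphisms $p_k:S^3\to\Sigma_k$ such that the solid tori forming $V_k:=p_k^{-1}(X_k)$ have cores of length at most $2^{-k}\ell_0$. Start with any $p_0$, and let $\ell_0$ be the length of the core of $V_0$.

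Given $p_k$, each component of $V_k$ is an embedded copy of $\gamma\times\dd$, where $\gamma$ is a circle of length one. Let $\ell$ be the length of its core in $S^3$. The solid tori $p_k^{-1}(\Psi_k^{-1}(X_{k+1}))$ inside it are fixed solid tori of one of our patterns. By Proposition \ref{prop:pattern}$(3)$, we can isotope their cores so that their projections to $\gamma$ have length less than $1/4$. Next reparametrize $\gamma$, by an isotopy, so that the core has constant speed $\ell$ in $S^3$. After we contract the factor $\dd$ sufficiently, the new cores have length at most $\ell/2$ in $S^3$. Finally, shrink the new solid tori into the $2^{-k}$-neighborhoods of their cores.

These isotopies extend to a diffeomorphism $h_k$ of $S^3$ which is supported in $V_k$ and preserves its components. Put
\[p_{k+1}:=\Psi_k\circ p_k\circ h_k^{-1}.\]
This completes the induction. We have $V_{k+1}\subset V_k$, and the diameters of the components of $V_k$ tend to zero.

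For $m\geq k$, we have $p_m=p_k$ outside $V_k$, and for $a\in V_k$ the points $p_m(a)$ and $p_k(a)$ lie in the same component of $X_k$. Hence $p_k$ converges uniformly to a continuous map $p:S^3\to\Sigma$. It maps $V:=\bigcap_kV_k$ into $X$, and $S^3\setminus V$ bijectively onto $\Sigma\setminus X$. Its image is compact and meets every block, so $p$ is onto.

Suppose that $a,a'\in V$ and $p(a)=p(a')$. Then $p_{k+1}(a)$ and $p_{k+1}(a')$ lie in the same block of generation $k+1$. By Proposition \ref{prop:pattern}$(2)$, the points $a$ and $a'$ lie in the same component of $V_k$. This holds for every $k$, so $a=a'$. Thus $p$ is a homeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let first $n=4$. By Lemma \ref{lem:sphere} and the Jordan--Brouwer theorem, $\Sigma$ has two complementary domains and is the boundary of each. Outside $X_0$ we have $\mr=\mr_0$, so $\mr$ interchanges the two domains. Hence it is a bi-Lipschitz reflection over $\Sigma$.

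The core of $e_0$ is a round $2$-sphere. The fundamental group of its exterior is therefore infinite cyclic, and is generated by a meridian $\mu$. We choose $\mu$ disjoint from $\{x_1=0\}$, so that it lies in a complementary domain $\Omega$ of $\Sigma$. Sending $\mu$ to the generator of $\Gamma$ indexed by the empty word defines an adapted homomorphism. By Lemma \ref{lem:group} it extends successively to the exteriors of all generations. Every compact subset of $\widehat{\rr^4}\setminus X$ lies in one of these exteriors. Since $X\subset\Sigma$, we obtain homomorphisms
\[\pi_1(\Omega)\to\pi_1(\widehat{\rr^4}\setminus X)\to\Gamma\]
whose composition is nontrivial on $\mu$. If $\pi_1(\Omega)$ were finitely generated, its image would be a nontrivial free group, and $\pi_1(\Omega)$ would map onto $\zz$. This is impossible, because $H_1(\Omega;\zz)=0$ by Alexander duality. The other complementary domain is homeomorphic to $\Omega$ via $\mr$.

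For $n>4$, take $\mr\times\id$ on $\rr^4\times\rr^{n-4}$. Its fixed set $(\Sigma\setminus\{\infty\})\times\rr^{n-4}$ is closed in $\rr^n$ and homeomorphic to $\rr^{n-1}$. Together with $\infty$ it is a topological $(n-1)$-sphere. The complementary domains are $\Omega\times\rr^{n-4}$ and its mirror image, so their fundamental groups are as before.

Every bi-Lipschitz homeomorphism $F$ of $\rr^n$ has $1+|F(x)|$ comparable to $1+|x|$, and is therefore bi-Lipschitz in the spherical metric as well. Finally, the complementary domains of a polyhedron in $\widehat{\rr^n}$ have finitely generated fundamental groups. Hence our spheres are wild.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ext}}

\begin{proof}[Proof of Theorem \ref{thm:ext}]
Write points of $\rr^n$ as $(x,z)\in\rr^4\times\rr^{n-4}$, and let $Z=X\times\rr^{n-4}$. The children of a block occupy at most a fixed fraction, less than one, of its volume. Hence $Z$ has measure zero. Off $Z$, the fixed set is a smooth hypersurface, and near it the reflection is smoothly conjugate to the reflection in a hyperplane. By (\ref{eq:lip}) and a change of variables, $v:=Eu$ satisfies
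\[\|v\|_{W^{1,p}(\rr^n\setminus Z)}\leq C\|u\|_{W^{1,p}(\Omega)}.\]
It remains to show that $v\in W^{1,p}(\rr^n)$.

For every block $b$ of generation $k\geq1$, choose a smooth open collar $U_b$ of $\partial|b|$ outside $|b|$. We require the sets $|b|\cup U_b$ of this generation to be disjoint and contained in $X_{k-1}$. Choose also a smooth function $\eta_b$ which equals $1$ near $|b|$ and has compact support in $|b|\cup U_b$. We make these choices once for each parent in $\mb\cup\{e_0\}$, and transport them by similarities. Let $a_b(z)$ be the mean of $v(\cdot,z)$ over $U_b$. Define
\[v_k:=(1-\eta_b)v+\eta_ba_b\quad\text{on }(|b|\cup U_b)\times\rr^{n-4}\]
for each $b$ of generation $k$, and $v_k:=v$ elsewhere.

The collars are connected, and only finitely many triples $(|b|,U_b,\eta_b)$ occur up to similarity. The Poincar\'e inequality on $U_b$ controls $(v-a_b)D\eta_b$, and Jensen's inequality controls $a_b$ and $D_za_b$. Hence $v_k\in W^{1,p}(\rr^n)$ and
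\[\|v_k\|_{W^{1,p}((|b|\cup U_b)\times\rr^{n-4})}\leq C\|v\|_{W^{1,p}(U_b\times\rr^{n-4})},\]
with $C$ independent of $b$ and $k$. For $p<\infty$, summation over $b$ gives
\[\|v_k-v\|^p_{W^{1,p}(\rr^n\setminus Z)}\leq C\int_{(X_{k-1}\setminus X)\times\rr^{n-4}}\big(|v|^p+|Dv|^p\big)\longrightarrow0.\]
Since $Z$ has measure zero, $(v_k)$ is a Cauchy sequence in $W^{1,p}(\rr^n)$ with limit $v$. For $p=\infty$, the sequence is bounded in $W^{1,\infty}(\rr^n)$ and converges to $v$ almost everywhere. In both cases $v\in W^{1,p}(\rr^n)$, with the asserted bound.
\end{proof}

\end{document}
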